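# Uncountably many quasi-isometry classes of simple hyperbolic locally compact groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $2^{\aleph_0}$ pairwise non-quasi-isometric, locally finite, vertex-transitive hyperbolic graphs. Each has a simple non-discrete automorphism group, and none is quasi-isometric to a finitely generated group. This answers a question of de la Salle and Tessera, and settles the hyperbolic and unimodular cases of Woess's problem on transitive graphs and Cayley graphs. The main tool converts the isomorphism type of a quasi-transitive hyperbolic graph into the quasi-isometry type of another such graph.

## 1. Introduction

Graphs are connected and locally finite, apart from some auxiliary ones. A graph is *quasi-transitive* if its automorphism group has finitely many vertex orbits. Through Cayley–Abels graphs, compactly generated totally disconnected locally compact (t.d.l.c.) groups represent the same quasi-isometry classes as vertex-transitive graphs.

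Baumgartner, Möller and Willis [BMW] and Bywaters [By] studied hyperbolic t.d.l.c. groups by extending methods from discrete groups. This raises a basic question: do these groups have any large-scale geometry that discrete hyperbolic groups do not already have? The best previous results known to us are the following.

* Woess [W1] asked whether every vertex-transitive graph is quasi-isometric to a Cayley graph. Eskin, Fisher and Whyte [EFW] showed that the Diestel–Leader graphs $DL(p,q)$, $p\ne q$, are counterexamples. These are not hyperbolic. Hamann [Ha, §5] showed that if a hyperbolic counterexample exists, then a one-ended one exists.
* Woess [W2, final paragraph] asked for a counterexample with unimodular automorphism group. Deng [De] recently showed that the quasi-isometry classes of these Diestel–Leader graphs contain none.
* Answering a question of Cornulier, de la Salle and Tessera [ST] constructed $2^{\aleph_0}$ non-isomorphic large-scale simply connected vertex-transitive graphs. Their graphs are all quasi-isometric, and they asked whether there are uncountably many quasi-isometry classes.
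* Strengthening work of Smith [Sm], Giersbach [Gi] obtained $2^{\aleph_0}$ quasi-isometry classes of compactly generated non-discrete simple t.d.l.c. groups. These are built from finitely generated torsion groups and are not hyperbolic.

**Theorem A.** *There are $2^{\aleph_0}$ pairwise non-quasi-isometric vertex-transitive graphs $X$ such that:*

1. *$X$ is Gromov hyperbolic and one-ended;*
2. *$\operatorname{Aut}(X)$ is non-discrete and abstractly simple, hence unimodular;*
3. *every self-quasi-isometry of $X$ is at bounded distance from a unique automorphism;*
4. *$X$ is not quasi-isometric to any finitely generated group.*

Hyperbolic graphs are large-scale simply connected, so Theorem A answers the question of [ST] as well as the hyperbolic and unimodular versions of Woess's problem.

It follows from a general construction. Fix $n\ge2$. Call a graph $Y$ *admissible* if it is quasi-transitive and hyperbolic, has an edge, and $\partial Y$ contains no topological $(4n-1)$-sphere. Boundaries of bounded-degree hyperbolic graphs are finite-dimensional [BS, §9], so for a given $Y$ the last condition holds for all large $n$.

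**Theorem B.** *To each admissible $Y$ one can associate a one-ended hyperbolic graph $X(Y)$ and a closed group $G(Y)$ of automorphisms of $X(Y)$, acting cocompactly, with the following properties.*

* **(a)** *$X(Y)$ and $X(Y')$ are quasi-isometric if and only if $Y$ and $Y'$ are isomorphic.*
* **(b)** *Every self-quasi-isometry of $X(Y)$ is at bounded distance from a unique element of $G(Y)$.*
* **(c)** *Let $H$ be a compactly generated locally compact group quasi-isometric to $X(Y)$. Then there is a continuous proper homomorphism $H\to G(Y)$ with cocompact image, and an open subgroup of $H$ acts continuously, properly and cocompactly on $Y$. Moreover, $X(Y)$ is quasi-isometric to a finitely generated group if and only if $\operatorname{Aut}(Y)$ has a uniform lattice.*
* **(d)** *Suppose that $\operatorname{Aut}(Y)$ is generated by stabilisers of oriented edges, and that some two adjacent vertices lie in the same orbit. Then $G(Y)$ is abstractly simple.*

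A discrete group has trivial scale function and empty space of directions. Our construction also gives a hyperbolic geometry that forces the space of directions computed in [By] to be infinite.

**Theorem C.** *There is a one-ended hyperbolic vertex-transitive graph such that every compactly generated locally compact group $H$ quasi-isometric to it is non-unimodular. If $H$ is totally disconnected, then it has infinitely many directions, and their attracting points are dense in $\partial H$.*

**Sources of ideas.** Rigid vertex spaces and their patterns of edge spaces are used to control quasi-isometries in [MSW] and [MSSW]. Heim, MacManus and Mineh [HMM] use graphs of rigid spaces to realise all countable groups as quasi-isometry groups. The new feature here is that the construction is cocompact and remembers $Y$ up to isomorphism. Our input graphs combine the double covers of [ST] with Rips's construction [Ri]. The simplicity argument follows Tits [Ti].

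We write $\Lambda Z$ for the limit set of $Z$. We use standard facts about hyperbolic spaces [BH] without comment.

## 2. A rigid building block

Let $\mathbb H$ be quaternionic hyperbolic space of real dimension $4n$. By Pansu's theorem [Pa], every self-quasi-isometry of $\mathbb H$ is at bounded distance from an isometry.

The group $\operatorname{Isom}(\mathbb H)$ has cocompact lattices [Bor], and covolumes of lattices are bounded away from zero [KM]. We can therefore fix a cocompact lattice $P$ contained in no larger discrete subgroup. It is hyperbolic, with $\partial P=S^{4n-1}$. It has no non-trivial finite normal subgroup, because the fixed set of a finite normal subgroup is convex and $P$-invariant, hence is all of $\mathbb H$.

A subgroup $E\le P$ is *malnormal* if $E\cap pEp^{-1}=1$ for all $p\notin E$.

**Lemma 1.** *There are a free group $F$ with basis $f_1,\dots,f_r$, $r\geq 2$, and homomorphisms $\alpha,\beta:F\to P$ such that:*

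1. *the induced map $F*F\to P$ is injective, and its image $E$ is quasiconvex and malnormal;*
2. *each of the sets $\alpha(F)$ and $\{\alpha(f)^{-1}\beta(f):f\in F\}$ normally generates $P$.*

*Proof.* A non-elementary hyperbolic group without non-trivial finite normal subgroups contains a malnormal infinite cyclic subgroup [DGO, Theorem 2.24 and Proposition 4.33]. Let $\langle u\rangle\le P$ be one. Let $\ell\subset\mathbb H$ be the axis of $u$, let $\tau$ be its translation length, and fix $o\in\ell$.

The stabiliser of $\ell$ is $\langle u\rangle$, so the translates of $\ell$ can be oriented $P$-invariantly. Distinct translates have trivially intersecting stabilisers. For each $R$, the intersection of their $R$-neighbourhoods has diameter at most some $B(R)$.

Choose $v_1,\dots,v_r\in P\smallsetminus\langle u\rangle$ that generate $P$ together with $u$, and satisfy $v_1=v_2=v_3$. Put $v_{r+i}=v_i$ for $1\le i\le r$, and put $v_{-i}=v_i^{-1}$ for $1\le i\le 2r$. Given a large $M$, choose integers $\nu_i$, $i\in\{\pm1,\dots,\pm2r\}$, such that:

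* the differences $\nu_j-\nu_i$, indexed by ordered pairs $i\ne j$, are at least $M$ apart from each other and from $0$;
* with $m_i=\nu_i-\nu_{-i}$, we have
$$\gcd(m_1-m_2,\,m_1-m_3)=\gcd(m_{r+1}-m_{r+2},\,m_{r+1}-m_{r+3})=1.$$

To achieve this, choose the $\nu_i$ one at a time, each much larger than its predecessors. Choose $\nu_3$ and $\nu_{r+3}$ last, in suitable residue classes. Set
$$x_i=u^{\nu_i}v_iu^{-\nu_{-i}},\qquad\text{so that } x_{-i}=x_i^{-1}.$$

*Freeness and quasiconvexity.* Consider a sequence $(g_k)_{k\in\mathbb Z}$ in $E=\langle x_1,\dots,x_{2r}\rangle$ with $g_k=g_{k-1}x_{i_k}$ and $i_{k+1}\ne-i_k$. Put $\ell_k=g_k\ell$. Let $\sigma_k\subset\ell_k$ be the segment from $g_ku^{\nu_{-i_k}}o$ to $g_ku^{\nu_{i_{k+1}}}o$. Its signed length is
$$\tau(\nu_{i_{k+1}}-\nu_{-i_k}),\tag{1}$$
which has absolute value at least $\tau M$.

The end of $\sigma_k$ is within $\max_i d(o,v_io)$ of the start of $\sigma_{k+1}$. Since $\ell_k\ne\ell_{k+1}$, the Gromov products at the junctions are bounded independently of $M$. By the local-to-global principle, for large $M$ the segments form a quasigeodesic with constants independent of $M$. Hence $x_1,\dots,x_{2r}$ freely generate $E$, and $E$ is quasiconvex.

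*Malnormality.* Every oriented geodesic $\lambda$ with both ends in $\Lambda E$ follows such a quasigeodesic. It is thus a union of consecutive segments $\lambda_k$ whose endpoints are within $R$ of those of $\sigma_k$, where $R$ is independent of $M$.

For each translate $\ell'$ of $\ell$, the set $\lambda\cap N_R(\ell')$ is an interval. It meets $\lambda_k$ in length at most $B(R)$ unless $\ell'=\ell_k$. So for large $M$, this interval has length at most $2B(R)$ if $\ell'$ is none of the $\ell_k$. If $\ell'=\ell_k$, it is $\lambda_k$ extended by at most $B(R)$ at each end.

Consequently $\lambda$ determines, in a $P$-equivariant way, the sequence of lines $\ell_k$. It also determines the numbers (1) up to an error independent of $M$. For large $M$, it therefore determines the letters $i_k$.

Suppose $E\cap pEp^{-1}\ne1$. Then $p$ maps one geodesic with ends in $\Lambda E$ to another. It thus maps a pair $(g\ell,gx_i\ell)$ to a pair $(g'\ell,g'x_i\ell)$, with $g,g'\in E$ and the same $i$. The element $g'^{-1}pg$ stabilises both $\ell$ and $x_i\ell$, so it is trivial. Hence $p\in E$.

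*Normal generation.* Killing $x_1,\dots,x_r$ imposes the relations $v_i=u^{-m_i}$. Since $v_1=v_2=v_3$, the gcd condition gives $u=1$, and then every $v_i=1$. So $x_1,\dots,x_r$ normally generate $P$. The same holds for $x_{r+1},\dots,x_{2r}$. Take $\alpha(f_i)=x_i$ and $\beta(f_i)=x_ix_{r+i}$. ∎

We use the standard consequences of quasiconvexity and malnormality; see [GMRS]. The sets $p\Lambda E$, for $pE\in P/E$, are pairwise disjoint Cantor sets, and only finitely many have diameter above any given $\varepsilon>0$. Call this family $\mathcal P$. In a Cayley graph of $P$, the nearest-point projection of one coset of $E$ to another has uniformly bounded diameter.

**Lemma 2.** *A quasi-isometry $P\to P$ whose boundary map permutes $\mathcal P$ is at bounded distance from a left translation. The bound depends only on the quasi-isometry constants.*

*Proof.* Let $Q$ be the group of isometries of $\mathbb H$ that permute $\mathcal P$. The family $\mathcal P$ is closed and discrete in the space of compact subsets of $S^{4n-1}$ having more than one point. So $Q$ is closed, and its identity component preserves every member of $\mathcal P$.

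The union of $\mathcal P$ is dense and each member is nowhere dense. Hence every non-empty open set meets infinitely many members, and every singleton is a Hausdorff limit of members. The identity component of $Q$ therefore fixes the boundary pointwise, and so is trivial. Thus the Lie group $Q$ is discrete, and $Q=P$ by maximality.

By Pansu's theorem, the given boundary map is induced by an element of $Q=P$. Finally, the distance between two quasi-isometries of $P$ with the same boundary map is bounded in terms of their constants. ∎

## 3. The graph $X(Y)$

Let $Y$ be admissible, with vertex set $V$. Let $A$ be its set of oriented edges $e=(e^-,e^+)$, with both orientations included. Take a copy $F_y=\{f_y\}$ of $F$ for each $y\in V$, and a copy $P_e=\{p_e\}$ of $P$ for each $e\in A$. Let $\Pi$ be the free product of all these groups, modulo the relations
$$\alpha(f)_e=f_{e^-},\qquad \beta(f)_e=f_{e^+}.$$
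This is the fundamental group of a star-shaped graph of groups. The central group is the free product $\Phi$ of the $F_y$, the outer groups are the $P_e$, and the edge groups are $E_e=F_{e^-}*F_{e^+}$. Let $T$ be its Bass–Serre tree.

The vertices of $X=X(Y)$ are the *points* $(\gamma,y)\in\Pi\times V$ and the *frames* $(\gamma,e)\in\Pi\times A$. Define a right action of $F$ on points, a right action of $P$ on frames, and the two *ends* of a frame, by
$$(\gamma,y)\cdot f=(\gamma f_y,y),\qquad(\gamma,e)\cdot p=(\gamma p_e,e),\qquad(\gamma,e)^\pm=(\gamma,e^\pm).$$
A frame is determined by its ordered pair of ends, and every point equals $x^-$ for some frame $x$. Moreover,
$$(x\cdot\alpha(f))^-=x^-\cdot f,\qquad (x\cdot\beta(f))^+=x^+\cdot f.\tag{2}$$

Fix a finite generating set $S$ of $P$ with $1\notin S$. The edges of $X$ are as follows:

* each frame $x$ spans a triangle with $x^-$ and $x^+$;
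* each point $v$ is joined to $v\cdot f_i$, for $1\le i\le r$;
* each frame $x$ is joined to $x\cdot s$, for $s\in S$.

This graph is connected and locally finite.

A *framed isomorphism* $X(Y)\to X(Y')$ is a bijection that takes points to points and frames to frames, and commutes with the two actions and the two end maps. Let $G(Y)$ be the group of framed automorphisms of $X$. It is closed in $\operatorname{Aut}(X)$. It contains $\Pi\rtimes\operatorname{Aut}(Y)$, where $\Pi$ acts by left multiplication and $\operatorname{Aut}(Y)$ acts naturally on both coordinates. In particular, $G(Y)$ acts cocompactly.

We need names for four kinds of subsets.

* A *sheet* is a set $\{\gamma\}\times V$. With the edges $x^-x^+$, it is a copy of $Y$. Framed isomorphisms map sheets isomorphically onto sheets.
* A *web* is a set $\gamma\Phi\times V$. Collapsing its sheets gives a Cayley tree of the free group $\Phi$. So a web consists of copies of $Y$ joined by separating edges, and is hyperbolic.
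* A *block* is a $P$-orbit of frames $\gamma P_e\times\{e\}$. It spans a Cayley graph of $P$.
* A *gate* is an $E$-orbit of frames $\gamma E_e\times\{e\}$. An orbit map $p\mapsto x\cdot p$ identifies the gates of a block with the cosets $pE$.

The webs and blocks, which we call *vertex spaces*, partition the vertices of $X$ and correspond to the vertices of $T$. The gates correspond to the edges of $T$. An edge of $X$ joining different vertex spaces has the form $xx^\pm$, and lies over the edge of $T$ given by the gate containing $x$.

For a frame $x$, the map $q\mapsto(x\cdot q)^-$ embeds $E$ in a web. It distorts the word metric by a factor between $1$ and $3$; the lower bound follows by counting separating edges. So $E$ embeds uniformly quasi-isometrically on both sides of every gate.

**Proposition 3.** *$X$ is hyperbolic, and its vertex spaces are uniformly quasi-isometrically embedded.*

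*Proof.* We use the following criterion [Bow, Proposition 3.1]. Suppose that each pair of vertices $x,y$ lies in a connected subgraph $L(x,y)$, and that for some $h$:

* $L(x,y)$ has diameter at most $h$ whenever $d(x,y)\le1$;
* $L(x,y)$ lies in the $h$-neighbourhood of $L(x,z)\cup L(z,y)$ for all $x,y,z$.

Then the graph is hyperbolic, and $L(x,y)$ is at uniformly bounded Hausdorff distance from any geodesic from $x$ to $y$.

In this proof, "close" refers to a uniform bound, and geodesics are taken inside vertex spaces. A *port* of a block is either a gate or a single vertex. If $C,C'$ are ports of one block and are not the same gate, then the projection of $C'$ to $C$ has bounded diameter. Fix a vertex $p(C,C')$ in that projection. We use two standard facts.

**(F1)** If $a,b$ lie in one gate, then $[a,b]$ and $[a^-,b^-]$ are Hausdorff close in $X$. This follows from the Morse lemma applied to the two embeddings of $E$.

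**(F2)** If $a\in C'$ and $b\in C''$, then $[p(C,C'),p(C,C'')]$ either has bounded length or lies close to $[a,b]$. This is the usual property of projections to quasiconvex sets.

Given vertices $x,y$, consider the geodesic of $T$ between their vertex spaces. In each block on it, let $C_x$ be $\{x\}$ if the block contains $x$, and the gate facing $x$ otherwise. Define $C_y$ likewise, and put $p_{xy}=p(C_x,C_y)$. The path $L(x,y)$ crosses this block along $[p_{xy},p_{yx}]$. Complete these segments to a path from $x$ to $y$ using edges $aa^-$ and one geodesic in each web on the way. If $x,y$ are adjacent, this path has length at most $2$.

Now take $x,y,z$, and put $N=L(x,z)\cup L(z,y)$. Their vertex spaces span a tripod in $T$, with centre $m$. On the $x$-leg, the paths $L(x,y)$ and $L(x,z)$ have the same entry and exit vertices in every block other than $m$. The analogous statement holds on the other legs.

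If $m$ is a web, the three paths form a geodesic triangle in $m$ and are pairwise close along the legs. So $L(x,y)$ lies close to $N$.

Suppose $m$ is a block. We only need to examine $m$ and the adjacent webs. In $m$, put
$$s_x=[p_{xy},p_{xz}],\qquad s_y=[p_{yx},p_{yz}],\qquad s_z=[p_{zx},p_{zy}].$$
By (F2), $s_x$ lies close to $\{p_{xz}\}\cup[p_{yz},p_{zy}]$, and hence to $N$. The same argument applies to $s_y$.

If $z\in m$, then $s_z=\{z\}$. Otherwise, in the adjacent web on the $z$-leg, $N$ contains geodesics from a common vertex to $p_{zx}^-$ and to $p_{zy}^-$. Thin triangles and (F1) then show that $s_z$ lies close to $N$.

The segment $[p_{xy},p_{yx}]$ is therefore one side of a geodesic hexagon in $m$ whose other five sides lie close to $N$. So it too lies close to $N$. In the adjacent web on the $x$-leg, if there is one, thin triangles and (F1) put $L(x,y)$ close to $L(x,z)\cup s_x$. The $y$-leg is handled in the same way. This verifies the criterion.

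If $x,y$ lie in one vertex space, then so does $L(x,y)$. Hence vertex spaces are uniformly quasiconvex. They are also uniformly properly embedded, because $G(Y)$ permutes them and has finitely many orbits on pairs of vertices at any given distance. These two properties give the last assertion. ∎

Thus the limit set of a block is a $(4n-1)$-sphere, and the limit set of a gate is a Cantor set.

**Lemma 4.** *$X$ is one-ended.*

*Proof.* By (2), if a block contains a frame with end $v$, then its limit set contains the non-empty set $\Lambda(v\cdot F)$. Adjacent points are ends of frames in a common block. As $X$ is connected, the union $\Omega$ of the limit sets of all blocks is connected.

Every vertex is uniformly close to a geodesic with both endpoints in $\Omega$, so $\Omega$ is dense in $\partial X$. Hence $\partial X$ is connected and non-empty. ∎

## 4. Rigidity

**Lemma 5.** *Let the vertices of a hyperbolic graph $Z$ be partitioned into non-empty sets $Z_t$, indexed by the vertices of a tree, so that the projection to the tree is $1$-Lipschitz. For an edge $\epsilon$ of the tree, let $K_\epsilon$ be the set of endpoints of the edges of $Z$ lying over $\epsilon$. Suppose that the sets $K_\epsilon$ are uniformly quasiconvex and have totally disconnected (possibly empty) limit sets. Then every topological sphere $\Sigma\subset\partial Z$ of dimension at least $2$ lies in some $\Lambda Z_t$.*

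*Proof.* Each $\epsilon$ divides $Z$ into two *halves*, and every path between them meets $K_\epsilon$. So the halves are uniformly quasiconvex, and their limit sets cover $\partial Z$ and intersect within $\Lambda K_\epsilon$.

A closed totally disconnected subset of $\Sigma$ has connected dense complement. Hence $\Sigma$ lies in the limit set of exactly one half. Orient $\epsilon$ towards that half.

Fix a vertex $z$ on a geodesic with both endpoints in $\Sigma$. It is uniformly close to every chosen half. So all edges far from the image of $z$ point towards it, and there is no infinite directed ray. Thus there is a vertex $t$ towards which all incident edges point.

Let $\xi\in\Sigma$, and take a geodesic ray to $\xi$. If the ray meets $Z_t$ infinitely often, then $\xi\in\Lambda Z_t$. Otherwise it eventually stays in the unchosen half of some edge $\epsilon$ at $t$. In that case $\xi\in\Lambda K_\epsilon\subset\Lambda Z_t$. ∎

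**Lemma 6.** *The map $Z\mapsto\Lambda Z$ is a bijection from blocks to topological $(4n-1)$-spheres in $\partial X$. The limit sets of the gates of a block $Z$ are exactly the maximal sets of the form $\Lambda Z\cap\Lambda Z'$, where $Z'\ne Z$ is a block.*

*Proof.* By Lemma 5, a $(4n-1)$-sphere $\Sigma$ lies in the limit set of a vertex space. If that space were a web, applying Lemma 5 to its partition into sheets would embed $\Sigma$ in $\partial Y$, contrary to admissibility. So $\Sigma\subset\Lambda Z$ for a block $Z$. Equality follows from invariance of domain.

If $Z'\ne Z$ is a block and $C$ is the gate of $Z$ facing $Z'$, then $\Lambda Z\cap\Lambda Z'\subset\Lambda C$. In particular, $\Lambda Z\neq\Lambda Z'$.

Conversely, let $\bar e$ be the reverse of $e$, so that $E_{\bar e}=E_e$. The gate $\gamma E_e\times\{e\}$ is at Hausdorff distance at most $2$ from the gate $\gamma E_{\bar e}\times\{\bar e\}$, which lies in a different block. So every $\Lambda C$ occurs as an intersection. The limit sets of distinct gates of $Z$ are disjoint, and the lemma follows. ∎

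The next lemma is what makes individual points visible at large scale.

**Lemma 7.** *If $v,w$ are points and $\sup_{f\in F}d(v\cdot f,w\cdot f)<\infty$, then $v=w$.*

*Proof.* We may assume $v=(1,y)$ and $w=(\gamma,y')$. By local finiteness, the set $\{f_y^{-1}\gamma f_{y'}:f\in F\}$ is finite. So there is a finite-index subgroup $F_0\le F$ such that
$$\gamma f_{y'}\gamma^{-1}=f_y\quad\text{for all }f\in F_0.$$

An element of $\Pi$ that fixes two web vertices of $T$ fixes two edges at some block vertex. It is then trivial, because $E$ is malnormal in $P$. Thus $\Phi$ is malnormal in $\Pi$, and so $\gamma\in\Phi$.

In the free product $\Phi$, the displayed equation forces $y=y'$ and $\gamma\in F_y$. Then $\gamma$ centralises a finite-index subgroup of a non-abelian free group, so $\gamma=1$. ∎

**Theorem 8.** *Every quasi-isometry $\varphi:X(Y)\to X(Y')$ is at bounded distance from a unique framed isomorphism. The bound depends only on $Y$, $Y'$ and the constants of $\varphi$.*

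*Proof.* By Lemma 6, the boundary map of $\varphi$ induces a bijection $Z\mapsto Z'$ on blocks. It matches the limit sets of the gates of $Z$ with those of $Z'$.

Each block is uniformly Hausdorff close to the union of the geodesics with both endpoints in its limit set. So $\varphi(Z)$ is uniformly Hausdorff close to $Z'$. Identify $Z$ and $Z'$ with $P$ by orbit maps. By Lemma 2, $\varphi|_Z$ is uniformly close to a left translation, that is, to a bijection $Z\to Z'$ commuting with the right action of $P$.

Together these maps form a $P$-equivariant bijection $g$ from the frames of $X(Y)$ to the frames of $X(Y')$. It is uniformly close to $\varphi$.

Write $\iota_-=\alpha$ and $\iota_+=\beta$. By (2) and Lemma 7, for frames $x,z$ and signs $s,t$,
$$x^s=z^t\iff\sup_{f\in F}d\big(x\cdot\iota_s(f),\,z\cdot\iota_t(f)\big)<\infty.$$
Since $g$ is equivariant and close to a quasi-isometry, the right side holds for $x,z$ if and only if it holds for $g(x),g(z)$. So the rule $g(x^\pm)=g(x)^\pm$ defines a bijection on points. It is $F$-equivariant by (2), and it is uniformly close to $\varphi$. This proves existence.

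Two framed isomorphisms at bounded distance agree on points by Lemma 7. They then agree on frames, since frames are determined by their ends. ∎

**Proof of Theorem B(a)–(c).** Parts (a) and (b) follow from Theorem 8, because framed isomorphisms preserve sheets.

For (c), give $H$ the word metric of a compact generating neighbourhood of $1$, and let $q:H\to X$ be a quasi-isometry. Transport the left translations of $H$ to $X$ through $q$, and apply Theorem 8. By uniqueness, we obtain a homomorphism $\rho:H\to G(Y)$, and
$$\sup_{h,k\in H}d\big(\rho(h)q(k),q(hk)\big)<\infty.$$
So the action is cobounded, and a subset of $H$ is relatively compact if and only if its image is.

To prove continuity, let $h_i\to1$ be a net. Then $\rho(h_i)$ eventually lies in a compact set; let $g$ be any cluster point. For each fixed $k\in H$, we eventually have $d(h_ik,k)\le1$. So $g$ moves all the vertices $q(k)$ by a uniformly bounded amount, and $g=1$ by Theorem 8. Hence $\rho$ is continuous.

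The sheets form an $H$-invariant partition of the points. The stabiliser of a sheet is therefore open, and it acts properly and cocompactly on that sheet. If $H$ is discrete, this gives a uniform lattice in $\operatorname{Aut}(Y)$. Conversely, if $\Gamma\le\operatorname{Aut}(Y)$ is a uniform lattice, then the discrete group $\Pi\rtimes\Gamma$ acts properly and cocompactly on $X$. ∎

## 5. Simplicity

**Proof of Theorem B(d).** Write $G=G(Y)$.

*Step 1: $G$ is generated by stabilisers of frames.* Let $G^+$ be the subgroup they generate, which is normal. The stabiliser of $e$ in $\operatorname{Aut}(Y)$ fixes the frame $(1,e)$, so $\operatorname{Aut}(Y)\le G^+$.

Choose $e\in A$ and $\theta\in\operatorname{Aut}(Y)$ with $\theta(e^-)=e^+$. Then $\theta f_{e^-}\theta^{-1}=f_{e^+}$, so $(\alpha(f)^{-1}\beta(f))_e\in G^+$ for all $f\in F$. Lemma 1(2) gives $P_e\le G^+$, and in particular $F_{e^-}\le G^+$.

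Whenever $F_y\le G^+$ and $(y,y')\in A$, Lemma 1(2) also gives $P_{(y,y')}\le G^+$, and hence $F_{y'}\le G^+$. As $Y$ is connected, $\Pi\le G^+$.

Finally, any element of $G$ can be multiplied by an element of $\Pi\rtimes\operatorname{Aut}(Y)$ so as to fix the sheet $\{1\}\times V$ pointwise. It then fixes a frame. Thus $G=G^+$.

*Step 2: $G$ is generated by elements supported in halves.* Each edge of $T$ divides $X$ into two halves. For a half $D$, let $R(D)\le G$ be the subgroup fixing every vertex outside $D$.

Suppose $g$ fixes a frame. Then it fixes the block of that frame pointwise. Take a gate $C$ of this block, with halves $D$ and $D'$. The element $g$ preserves both halves. It also fixes all endpoints of edges between them, since these are the vertices $x$ and $x^\pm$ with $x\in C$. So the restriction of $g$ to either half, extended by the identity, is a framed automorphism. Hence $g\in R(D)R(D')$.

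*Step 3: every non-trivial normal subgroup $N\le G$ contains an element that is hyperbolic on $T$.* In $T$, blocks have infinite degree and webs have degree at least $2$. The stabiliser of a block is transitive on the edges at that block. There are no inversions.

The action on $T$ is faithful. Indeed, an element of the kernel acts on each block as a left translation preserving every coset of $E$, and such a translation is trivial by malnormality.

Take $1\ne g\in N$. If $g$ is elliptic, choose a block $w$ that it does not fix. The fixed tree of $g$ lies in one component of $T\smallsetminus\{w\}$. Conjugating by a suitable element fixing $w$ gives $g'\in N$ whose fixed tree lies in another component. A product of two elliptic elements with disjoint fixed trees is hyperbolic, so $gg'$ is hyperbolic.

*Step 4: $N$ contains every $R(D)$.* Let $h\in N$ be hyperbolic on $T$, and let $T_D$ be the half-tree corresponding to $D$. Choose a block $w$ lying neither in $T_D$ nor on the axis of $h$. After conjugating $h$ by an element fixing $w$, we may assume that $w$ separates this axis from $T_D$.

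The half-trees $h^kT_D$ then miss the axis and project to distinct vertices of it. So the halves $h^kD$ are pairwise disjoint, with no edges between them.

Given $g\in R(D)$, define $\tilde g$ to be $h^kgh^{-k}$ on $h^kD$ for each $k\ge0$, and the identity elsewhere. On each edge of $X$, the bijection $\tilde g$ agrees with an element of $G$, so $\tilde g\in G$. Now
$$g=\tilde g\,h\,\tilde g^{-1}h^{-1}\in N.$$
By Step 2, $N=G$. ∎

## 6. Continuum many input graphs

**Lemma 9.** *There is a hyperbolic group $\Gamma$, generated by four involutions $s_1,\dots,s_4$, with a subgroup $N=\langle a,b\rangle$ such that $|H^2(N;\mathbb F_2)|=2^{\aleph_0}$.*

*Proof.* Let $\sigma$ be the automorphism of the free group on $a,b,t$ that inverts each generator. Put
$$r_1=tat^{-1}\prod_{k=101}^{200}ab^k,\qquad r_2=tbt^{-1}\prod_{k=201}^{300}ab^k,$$
and let $\Gamma_0=\langle a,b,t\mid r_1,r_2,\sigma(r_1),\sigma(r_2)\rangle$.

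Consider the eight cyclic words given by the relators and their inverses. A word $(ab^jab^ka)^{\pm1}$ with $j,k>100$ occurs in at most one position among them. Every subword of length $1600$ contains such a word, and the relators have length greater than $15000$. So the presentation satisfies $C'(1/6)$, and no relator is a proper power. Hence $\Gamma_0$ is hyperbolic and its presentation complex is aspherical.

The relations show that $N=\langle a,b\rangle$ is normal, with $\Gamma_0/N\cong\mathbb Z$. The corresponding infinite cyclic cover is a $K(N,1)$. Its cellular chain complex over $\mathbb F_2$ has the form
$$0\to R^4\to R^3\to R\to 0,\qquad R=\mathbb F_2[t^{\pm1}].$$
Thus $H_2(N;\mathbb F_2)$ is a non-zero submodule of $R^4$, and has countably infinite dimension over $\mathbb F_2$. Its dual $H^2(N;\mathbb F_2)$ has cardinality $2^{\aleph_0}$.

Take $\Gamma=\Gamma_0\rtimes\langle\sigma\rangle$. It is generated by the involutions $\sigma,a\sigma,b\sigma,t\sigma$. ∎

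**Proposition 10.** *There are $2^{\aleph_0}$ pairwise non-isomorphic quasi-transitive graphs that are quasi-isometric to $\Gamma$, have non-discrete automorphism groups, and satisfy the hypotheses of Theorem B(d).*

*Proof.* Let $\mathcal C$ be the disconnected graph with vertex set $\Gamma$ and an edge $(\gamma,x)$ from $\gamma$ to $\gamma x$ for each $x\in\{a,b\}$. Its components are copies of the Cayley graph of $N$. They are permuted transitively by $\Gamma$, and the component of $1$ has stabiliser $N$.

Let $J$ be the kernel of the map from the free group $F(a,b)$ onto $N$. Then
$$H^1(\mathcal C;\mathbb F_2)^\Gamma\cong H^1(J;\mathbb F_2)^N.$$
Since $H^2(F(a,b);\mathbb F_2)=0$, the five-term exact sequence shows that this group maps onto $H^2(N;\mathbb F_2)$. So $H^1(\mathcal C;\mathbb F_2)$ has $2^{\aleph_0}$ $\Gamma$-invariant classes. For each one, choose a representative $c:\Gamma\times\{a,b\}\to\mathbb F_2$.

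Build a vertex-coloured graph $W_c$ as follows.

* Start with the elements of $\Gamma$, coloured $1$.
* For each $i$ and each coset $\gamma\langle s_i\rangle$, add a vertex of colour $1+i$, joined to the two elements of the coset.
* For each $\gamma$, add vertices $(\gamma,0)$ and $(\gamma,1)$ of colour $6$, forming a triangle with $\gamma$.
* For each $(\gamma,\varepsilon)\in\Gamma\times\mathbb F_2$ and each $x\in\{a,b\}$, add a path of length $3$ from $(\gamma,\varepsilon)$ to $(\gamma x,\varepsilon+c(\gamma,x))$. Colour its inner vertices, in order, $7,8$ if $x=a$ and $9,10$ if $x=b$.

Let $Y_c$ be the uncoloured graph obtained by attaching $j$ leaves to each vertex of colour $j$. It has bounded degree and is quasi-isometric to $\Gamma$.

Since $W_c$ has no leaves, an isomorphism $Y_c\to Y_{c'}$ restricts to a colour-preserving isomorphism $W_c\to W_{c'}$. Conversely, every colour-preserving isomorphism extends to the leaves.

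Such an isomorphism acts on $\Gamma$ as left translation by some $\gamma_0$, because it commutes with right multiplication by each $s_i$. It therefore maps $(\gamma,\varepsilon)$ to $(\gamma_0\gamma,\varepsilon+\psi(\gamma))$ for some $\psi:\Gamma\to\mathbb F_2$. A pair $(\gamma_0,\psi)$ arises in this way exactly when
$$c'(\gamma_0\gamma,x)=c(\gamma,x)+\psi(\gamma)+\psi(\gamma x)\quad\text{for all }\gamma,x.\tag{3}$$
The class of $c'$ is invariant, so (3) forces $[c]=[c']$. Hence the graphs $Y_c$ are pairwise non-isomorphic.

When $c'=c$, invariance says that (3) has a solution $\psi$ for every $\gamma_0$. So the homomorphism $\operatorname{Aut}(Y_c)\to\Gamma$ is onto, and $Y_c$ is quasi-transitive.

The kernel of this homomorphism fixes the oriented edge from $1$ to $\langle s_1\rangle$. Each $s_i$ has a lift fixing the vertex $\langle s_i\rangle$, and the lift can be chosen to fix a leaf at that vertex. So stabilisers of oriented edges generate $\operatorname{Aut}(Y_c)$.

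The solution $\gamma_0=1$, $\psi\equiv1$ exchanges the adjacent vertices $(\gamma,0)$ and $(\gamma,1)$. Finally, permutations of the leaves show that $\operatorname{Aut}(Y_c)$ is non-discrete. ∎

## 7. Proofs of Theorems A and C

**Proof of Theorem A.** The graphs $Y_c$ all have boundary $\partial\Gamma$, so they are admissible for one common $n$. By Theorem B, the graphs $X(Y_c)$ are hyperbolic, one-ended and pairwise non-quasi-isometric, and the groups $G(Y_c)$ are simple. These groups are non-discrete, because their subgroups $\operatorname{Aut}(Y_c)$ already have infinite vertex stabilisers. They are unimodular, because they are simple and non-abelian.

A finitely generated group quasi-isometric to some $X(Y_c)$ is hyperbolic, and hence finitely presented. There are only countably many such groups, and each is quasi-isometric to at most one $X(Y_c)$. Discard the corresponding values of $c$. This leaves $2^{\aleph_0}$ values.

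It remains to replace $X=X(Y_c)$ by a vertex-transitive graph whose full automorphism group is $G=G(Y_c)$.

By hyperbolicity, there is $k$ such that every compact subgroup of $G$ has a vertex orbit of diameter at most $k$. Each compact subgroup thus lies in a set $\{g:d(v,gv)\le k\}$. These sets have bounded Haar measure, since $G$ is unimodular and acts cocompactly. A proper inclusion of compact open subgroups at least doubles the measure, so $G$ has a maximal compact open subgroup $U$.

Let $X'$ be a Cayley–Abels graph with vertex set $G/U$. It is $G$-equivariantly quasi-isometric to $X$, up to bounded error, and $G$ acts faithfully on it by simplicity. The proof of Theorem B(c) gives a continuous retraction $\operatorname{Aut}(X')\to G$ with compact kernel $K$.

The $K$-orbits form a $G$-invariant partition of $G/U$ into finite sets. The stabiliser in $G$ of the part containing the base vertex is compact and contains $U$, so it equals $U$. Hence the parts are singletons, $K=1$, and $\operatorname{Aut}(X')=G$. By Theorem B(b), $X'$ has property (3), and the other properties have already been established. ∎

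**Proof of Theorem C.** Let $Y$ be Trofimov's grandparent graph [Tr]. It is obtained from a $3$-regular tree with a chosen end by joining each vertex to its grandparent. It is vertex-transitive and quasi-isometric to a tree, hence admissible. Its automorphism group is the stabiliser of the end, which is non-unimodular.

Take a Cayley–Abels graph of $G(Y)$, and let $H$ be quasi-isometric to it. By Theorem B(c), an open subgroup of $H$ maps with compact kernel onto a closed cocompact subgroup of $\operatorname{Aut}(Y)$. Unimodularity passes to open subgroups, to quotients by compact normal subgroups, and from a closed cocompact subgroup to the whole group. Hence $H$ is non-unimodular.

Suppose $H$ is totally disconnected. Its modular function is $s(h)/s(h^{-1})$, where $s$ is the scale, so some element has scale greater than $1$.

The stabiliser in $H$ of a block acts on that block through a finite-index subgroup of $P$. It therefore contains loxodromic isometries of $X(Y)$ with disjoint pairs of fixed points, so $H$ fixes no boundary point.

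By the corollaries in [By, §4], a hyperbolic t.d.l.c. group with non-trivial scale and no fixed boundary point has infinitely many directions, and their attracting points are dense in its boundary. ∎
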